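# A short proof of the Hamilton decomposition theorem for robust expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kühn and Osthus proved that every large regular robust expander of even, linear degree has a Hamilton decomposition, which can be found in polynomial time. They deduced this from their theorem for digraphs. We give a short, self-contained proof of both theorems, including the deterministic algorithm. It uses no regularity lemma, no approximate decomposition and no earlier theorem on Hamilton cycles.

## 1. Introduction

Graphs are simple. Digraphs have no loops or parallel arcs, but may have cycles of length two. A digraph is *$r$-regular* if all its indegrees and outdegrees equal $r$. A *Hamilton decomposition* is a partition of the edge set into (directed) Hamilton cycles.

An $n$-vertex digraph is a *robust $(\nu,\tau)$-outexpander* if, for every vertex set $S$ with $\tau n\le |S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ inneighbours in $S$. A graph is a *robust $(\nu,\tau)$-expander* if the same holds with neighbours in place of inneighbours.

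**Theorem 1.** *Let $0<\alpha<1$ and $\tau=\alpha/2$. For every $\nu>0$ there is $n_0$ such that the following hold for $n\ge n_0$ and $r\ge\alpha n$.*

*(a) If $r$ is even, every $r$-regular robust $(\nu,\tau)$-expander on $n$ vertices has a Hamilton decomposition.*

*(b) Every $r$-regular robust $(\nu,\tau)$-outexpander on $n$ vertices has a Hamilton decomposition.*

*For fixed $\alpha$ and $\nu$, these decompositions can be found deterministically in time polynomial in $n$.*

### Previous work

Theorem 1, with an unspecified $\tau=\tau(\alpha)$, is due to Kühn and Osthus. Part (a) is [2, Theorem 1.2]. It is deduced there from part (b), the main theorem of [1], which also implies Kelly's conjecture for large regular tournaments.

The 85-page paper [1] uses Szemerédi's regularity lemma to build three successive absorbing structures. These absorb the leftover of an approximate decomposition, which comes from a separate 38-page paper of Osthus and Staden [3]. I know of no other proof of either part.

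Proofs without the regularity lemma are known for weaker conclusions. Lo and Patel [4] and DeBiasio [5] find single Hamilton cycles in robust outexpanders. Ferber, Long and Sudakov [6] find approximate decompositions of dense regular oriented graphs.

### What is new

The contribution of this paper is the proof. Its central object is a *ring*: essentially, a regular spanning subgraph of the blow-up of a long directed cycle, in which consecutive layers form expanders. We prove two statements.

1. Every sufficiently long and dense ring has a Hamilton decomposition (Proposition 3).
2. The given digraph splits **exactly** into polylogarithmically many such rings (Proposition 5).

No edges are left over in the second statement, so nothing has to be absorbed.

Several ingredients have precedents. Switches between two $1$-factors, and between three to change parity, are used in [1]. Combining random layers with a switching network goes back to Häggkvist and Thomason [7]. The two rounds of transpositions in (2) below are the "Hamilton router" of Bowtell, Montgomery, Müyesser and Pokrovskiy, as presented in [8]. Edges are shared among several random vertex partitions in [6], and a degree correction along short paths is used for orientations in [2].

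### Notation and tools

Write $\partial_H(U)$ for the number of edges of $H$ with exactly one end in $U$. For $0<\beta\le1$, a $k$-regular graph $H$ is a *$\beta$-expander* if $\partial_H(U)\ge\beta k|U|$ whenever $|U|\le |V(H)|/2$.

For a digraph $G$ on $V$, let $B(G)$ be the bipartite graph on two copies $V^+,V^-$ of $V$, with an edge $x^+y^-$ for each arc $xy$. We identify arcs with these edges. Perfect matchings of $B(G)$ are then the spanning unions of disjoint directed cycles in $G$. Sections 2 and 3 prove the following theorem, from which Section 4 deduces Theorem 1.

**Theorem 2.** *Let $0<\alpha,\beta\le 1$ and let $n$ be sufficiently large. If $G$ is an $r$-regular digraph on $n$ vertices, $r\ge\alpha n$, and $B(G)$ is a $\beta$-expander, then $G$ has a Hamilton decomposition.*

Besides Euler tours, Hall's theorem and König's theorem that regular bipartite graphs split into perfect matchings, we use only the following standard facts.

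- **Kővári–Sós–Turán** [9]. An $n$-vertex graph with no $K_{4,4}$ has $O(n^{7/4})$ edges.
- **Cheeger's inequality** [10, Theorem 2.4]. The second largest adjacency eigenvalue of a $k$-regular $\beta$-expander is at most $(1-\beta^2/2)k$.
- **Chernoff's bound** [11]. A sum $X$ of independent indicators with mean $\mu$ satisfies $\mathbb P(|X-\mu|\ge\mu/2)\le2e^{-\mu/12}$.
- **Bounded differences** (Azuma's inequality; see [12]). If $F$ is a function of independent variables, and changing the $i$th changes $F$ by at most $c_i$, then
$$\mathbb P(|F-\mathbb EF|\ge a)\le2\exp\Big(-a^2\Big/\,2\sum c_i^2\Big).$$
If instead $F$ is a function of $m$ independent uniform permutations of at most $n$ elements, and one transposition changes $F$ by at most $c$, the same bound holds with $mnc^2$ in place of $\sum c_i^2$.

## 2. Rings have Hamilton decompositions

Let $|V|=n$, $t\ge3$ and $s=\lceil n/t\rceil\ge t$. An ordering $v_1,\dots,v_n$ of $V$, with indices modulo $n$, defines a *layering* with *layers*
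$$V_j=\{v_{js+1},\dots,v_{js+s}\}\qquad(0\le j<t).$$
The layers cover $V$. They are disjoint, except that $Z=V_0\cap V_{t-1}$ has $ts-n<t$ elements. The *blocks* of the layering are
$$W_j=V_{j-1}^+\cup V_j^-\quad(1\le j<t),\qquad W_t=(V_{t-1}\setminus Z)^+\cup(V_0\setminus Z)^-.$$
They partition $V^+\cup V^-$. The two sides of each block have the same size, which is $n/t\pm t$. No block contains both copies of a vertex.

A *$(k,\beta)$-ring* on this layering is a $k$-regular bipartite graph $R$ with classes $V^+,V^-$ such that every edge lies inside a block and every $R[W_j]$ is a $\beta$-expander. We also view $R$ as a digraph on $V$.

**Proposition 3.** *For every $\beta$ there is $C$ such that every $(k,\beta)$-ring $R$ with $k\ge C\sqrt s$ and $t\ge C(s/k)^2$ has a Hamilton decomposition.*

Since $k\le s$, we have $k\ge C^2$, so $k$ is large. Put $d=\lfloor\beta k/4\rfloor$ and $L=\lceil2s/d\rceil$.

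**Lemma 4.** *Let $R'$ be obtained from $R$ by deleting the edges of a subgraph of maximum degree at most $d$.*

*(i) For $j<t$, any matching of at most $d$ edges in $R[W_j]$ can be completed to a perfect matching of $R[W_j]$ using edges of $R'$.*

*(ii) Let $j+L<t$ and $b\le d/2$. Given distinct $x_1,\dots,x_b\in V_j$ and distinct $y_1,\dots,y_b\in V_{j+L}$, there are perfect matchings of $R'[W_{j+1}],\dots,R'[W_{j+L}]$ whose composition takes each $x_a$ to $y_a$.*

*Proof.* Let $X,Y$ be the two sides of a block other than $W_t$. We claim that every nonempty $S\subseteq X$ satisfies
$$|N_{R'}(S)|\ge\min\{s,\ |S|+d\}.\tag{1}$$
Suppose that $T=N_{R'}(S)\ne Y$. Put $U=S\cup T$ and $\mu=\min\{|U|,2s-|U|\}$. Both $T$ and $X\setminus S$ contain the $R'$-neighbourhood of a vertex, so $\mu\ge k/2$. All edges between $S$ and $Y\setminus T$ were deleted, so there are at most $d\mu$ of them. As $R$ is regular,
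$$k(|T|-|S|)=\partial_R(U)-2e_R(S,Y\setminus T)\ge(\beta k-2d)\mu\ge\beta k^2/4.$$
This proves (1). Hall's condition therefore survives the removal of equally many, and at most $d$, vertices from each side. This gives (i).

For (ii), we find disjoint directed paths from $x_a$ to $y_a$ through consecutive layers, one at a time. The earlier paths occupy fewer than $d/2$ vertices of each layer. Consider the vertices of each successive layer that can be reached from $x_a$ while avoiding those paths. By (1), their number grows by at least $d/2$ per layer until all unoccupied vertices are reached, and this then persists. So $y_a$ is reached after $L$ steps. Finally, apply (i) in each block. ∎

*Proof of Proposition 3.* We colour the edges of $R$ with colours $1,\dots,k$ so that every colour class is a perfect matching. We plant switches in this colouring, and then flip some of them to make every colour a Hamilton cycle.

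**Switches.** Identify $V_0$ with $[s]$. The *wire* $(i,p)$ is the path of colour $i$ that starts at $p\in V_0$ and runs through $V_1,\dots,V_{t-1}$. A *slot* is a pair $(i,p)\in[k]\times[s-1]$. Its colour is $i$, and its two wires are $(i,p)$ and $(i,p+1)$.

Take $b\in\{2,3\}$ slots of distinct colours. A *switch* for them is a copy of $K_{2,b}$ in a block other than $W_t$, with vertices $u,u'\in V^+$ and $w_1,\dots,w_b\in V^-$, such that the two wires of the $a$th slot use $uw_a$ and $u'w_{a+1}$. Here indices are taken modulo $b$.

To *flip* the switch, exchange the colours of $uw_a$ and $u'w_a$ for every $a$. The colour of the $a$th slot now appears on $uw_{a+1}$ and $u'w_a$. So every colour class remains a perfect matching, and the two wires of each of these slots exchange their continuations.

Make two lists of slots, one for odd $p$ and one for even $p$. Order each by increasing $p$, and for equal $p$ by increasing $i$. A *request* is a pair of consecutive slots in a list, or the triple formed by the first three slots of a list. The slots of a request have distinct colours. We will plant one switch for each request.

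**Planting the switches.** Put $q=\lfloor d/5\rfloor\le k/20$. Cut $[k]$ and $[s-1]$ into as few intervals of length at most $q-1$ as possible. Classify the pairs in each list by their first slot $(i,p)$, recording the interval containing $i$, the interval containing $p$, and the parity of the slot's position in the list. Call each class a *batch*, and let each triple be a batch of its own.

There are $O_\beta(s/k)$ batches. The requests in a batch are disjoint, and involve at most $q$ colours and at most $q$ slots of each colour. Give each batch its own $L+1$ consecutive blocks among $W_1,\dots,W_{t-1}$, with all batches of the odd list first. This needs $O_\beta((s/k)^2)$ blocks, so it is possible when $C$ is large.

We colour the blocks in order. Suppose that we have reached the blocks of some batch. In the last of them, greedily choose a copy of $K_{2,b}$ for each request, and colour it as a switch for that request must be coloured. We make the copies edge-disjoint, and vertex-disjoint whenever they share a colour.

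To see that this is possible, note that the earlier copies are properly coloured with at most $q$ colours, so their union has maximum degree at most $q$. The copies sharing a colour with the present request cover at most $9q$ vertices on each side. Deleting all forbidden edges and vertices leaves minimum degree at least $k-10q\ge k/2$. A remaining vertex $u\in V^+$ thus starts at least $(k/2)(k/2-1)>2s$ paths of length two. Three of these end at the same vertex $u'$, which gives a $K_{2,3}$.

Now treat the colours $i$ of the batch in turn. The edges already coloured in its $L+1$ blocks form a graph of maximum degree at most $q\le d$. By Lemma 4(ii), we can choose uncoloured perfect matchings in the first $L$ blocks that lead the at most $2q$ relevant wires of colour $i$ to their prescribed vertices $u,u'$. By Lemma 4(i), we can complete the edges of colour $i$ in the last block to a perfect matching. Give all these edges colour $i$.

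The uncoloured edges in these blocks now form regular bipartite graphs. By König's theorem, we can colour them with the colours not involved in the batch. Blocks belonging to no batch are also coloured by König's theorem.

**Flipping.** Every directed cycle of $R$ meets $V_0$. Let $\pi_i$ be the permutation of $V_0$ that sends $p$ to the next vertex of $V_0$ on its cycle of colour $i$. Thus $\pi_i$ follows the wire $(i,p)$ and then, unless it has arrived in $Z$, takes one edge of $W_t$. Colour $i$ is a Hamilton cycle exactly when $\pi_i$ is a single cycle.

The switches are edge-disjoint, so we may flip any set of them. Let $x(i,p)\in\{0,1\}$ be the parity of the number of flipped switches whose requests contain the slot $(i,p)$. In each list, the indicator vectors of the consecutive pairs span all vectors of even weight over $\mathbb F_2$, and the triple has odd weight. **Hence every function $x$ from the slots to $\{0,1\}$ can be obtained.**

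Fix $i$, and label the vertices of each layer by the original wires of colour $i$ through them. A flip involving the slot $(i,p)$ acts on these labels as the transposition $\sigma_p=(p\ \ p+1)$. These transpositions commute when the values of $p$ have the same parity, and the switches with odd $p$ come first. So the flips replace $\pi_i$ by
$$\pi_i\circ\prod_{p\text{ even}}\sigma_p^{x(i,p)}\circ\prod_{p\text{ odd}}\sigma_p^{x(i,p)}.\tag{2}$$

Choose the exponents in (2) from left to right. Take $x(i,p)=1$ exactly when $p$ and $p+1$ lie in different cycles of the product so far; multiplying by $\sigma_p$ then merges those two cycles. No cycle is ever split. At the end, $p$ and $p+1$ lie in the same cycle for every $p$, so (2) is a single cycle. Making this choice for every $i$ gives a Hamilton decomposition. ∎

## 3. Splitting into rings

Let $G$ be as in Theorem 2, and let $B=B(G)$. Implied constants in this section depend only on $\alpha$ and $\beta$. Put
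$$\lambda=\lceil\log_2n\rceil^2,\qquad t=\lambda^3,\qquad m=\lambda^4,$$
and write $r=k_1+\dots+k_m$ with each $k_g\in\{\lfloor r/m\rfloor,\lceil r/m\rceil\}$.

**Proposition 5.** *There is $\beta'=\beta'(\alpha,\beta)>0$ such that $B$ is the edge-disjoint union of graphs $R_1,\dots,R_m$, where each $R_g$ is a $(k_g,\beta')$-ring on some layering with $t$ layers.*

We have $k_g=n^{1-o(1)}$ and $s/k_g=O(\lambda)$. Proposition 3 therefore applies to every $R_g$, so **Proposition 5 implies Theorem 2**. We prove the proposition in four steps.

### Step 1: many short paths

Let $u,v\in V(B)$ be copies of different vertices of $G$. We claim that there are an integer $\ell=\ell(u,v)$ with $2\le\ell=O(1)$ and a family $\mathcal P(u,v)$ of $\Omega(n^{\ell-1})$ paths of length $\ell$ from $u$ to $v$, none of which contains both copies of a vertex.

Let $A$ be the adjacency matrix of $B$, and let $M=(I+A/r)/2$. By Cheeger's inequality, the eigenvalues of $M$ on the orthogonal complement of the constant vector lie in $[0,1-\beta^2/4]$. Let $\mathbf a,\mathbf b$ be the indicator vectors of $N(u),N(v)$. For a large constant $J$,
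$$\mathbf a^{\mathsf T}M^J\mathbf b\ge\frac{r^2}{2n}-(1-\beta^2/4)^Jr\ge\frac{\alpha r}4.$$
The matrix $M^J$ is a convex combination of the matrices $(A/r)^j$ with $0\le j\le J$. So $\mathbf a^{\mathsf T}A^j\mathbf b\ge\alpha r^{j+1}/4$ for some such $j$. The left side counts the walks of length $\ell=j+2$ from $u$ to $v$. Only $O(n^{\ell-2})$ of them repeat a vertex of $G$, which proves the claim.

### Step 2: random layerings

Choose $m$ independent uniformly random orderings of $V$, and number their layerings $1,\dots,m$. For an edge $e$ of $B$, let $\Gamma(e)$ be the set of $g$ such that $e$ lies inside a block of layering $g$. Put $\rho_g(e)=1/|\Gamma(e)|$ if $g\in\Gamma(e)$, and $\rho_g(e)=0$ otherwise.

A *$(g,h)$-cell* is a nonempty intersection of a block of layering $g$ with a block of layering $h$. We allow $g=h$, in which case the cells are blocks. Put $\theta=1/t$ if $g=h$, and $\theta=1/t^2$ otherwise.

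With probability $1-o(1)$, all of the following hold.

- **(L1)** $1\le|\Gamma(e)|\le2\lambda$ for every edge $e$.
- **(L2)** Any three blocks from three different layerings have $2n/t^3\pm n^{2/3}$ common vertices.
- **(L3)** $\sum_{e\ni v}\rho_g(e)=r/m\pm n^{2/3}$ for all $v\in V(B)$ and all $g$.
- **(L4)** If distinct $u,v$ lie in the same $(g,h)$-cell, that cell contains $\theta^{\ell-1}|\mathcal P(u,v)|\pm n^{\ell-4/3}$ paths of $\mathcal P(u,v)$, where $\ell=\ell(u,v)$.

Indeed, given the positions of $O(1)$ vertices in an ordering, a specified copy of any other vertex lies in a specified block with probability $1/t+O(t/n)$. So $|\Gamma(e)|$ is a sum of independent indicators with mean $(1+o(1))\lambda$. By Chernoff's bound, (L1) fails with probability $n^{-\omega(1)}$.

For (L3), condition on the positions of $v$ in all orderings. For (L4), condition on those of $u$ and $v$. Put $\Delta=1$ for (L2) and (L3), and $\Delta=n^{\ell-2}$ for (L4). In each case, the expectation is within $O(mt\Delta)$ of the stated main term. This is immediate for (L2) and (L4).

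To check it for (L3), fix an edge $e$ at $v$. The events $\{h\in\Gamma(e)\}$, for $h\in[m]$, are independent. If each had probability exactly $1/t$, symmetry would give
$$\mathbb E\rho_g(e)=\frac{1-(1-1/t)^m}{m}=\frac1m+O(e^{-\lambda}).$$
The true probabilities change this by $O(mt/n)$. Now sum over the $r$ edges at $v$.

Transposing two unconditioned vertices in one ordering changes each quantity by $O(\Delta)$. By bounded differences, it is within $\Delta n^{3/5}$ of its main term, except with probability $\exp(-\Omega(n^{1/5}/m))$. A union bound proves (L2)–(L4). Fix layerings satisfying (L1)–(L4).

### Step 3: a random partition of the edges

Independently put each edge $e$ into one of the spanning subgraphs $H_1,\dots,H_m$ of $B$, choosing $H_g$ with probability $\rho_g(e)$. By (L1), this partitions all of $E(B)$. Every edge of $H_g$ lies inside a block of layering $g$.

A path from $u$ to $v$ is a *$(g,h)$-path* if it lies in one $(g,h)$-cell, its steps from $V^+$ to $V^-$ use edges of $H_g$, and its steps from $V^-$ to $V^+$ use edges of $H_h$. With probability $1-o(1)$, both of the following hold.

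- **(H1)** Every degree in $H_g$ is $k_g\pm3n^{2/3}$, for every $g$.
- **(H2)** If distinct $u,v$ lie in the same $(g,h)$-cell, the number of $(g,h)$-paths in $\mathcal P(u,v)$ is $\Omega((\theta n)^{\ell-1}\lambda^{-\ell})$. In particular, it is at least $n^{\ell-1-o(1)}$.

Property (H1) follows from (L3) and bounded differences. For (H2), a path in the cell becomes a $(g,h)$-path with probability at least $(2\lambda)^{-\ell}$, so (L4) gives the required expectation. Reassigning an edge at $u$ or $v$ changes the count by $O(n^{\ell-2})$. Reassigning any other edge changes it by $O(n^{\ell-3})$. The squares of these bounds sum to $O(n^{2\ell-3})$. So the count is within $n^{\ell-2}n^{3/5}$ of its mean, except with probability $\exp(-\Omega(n^{1/5}))$.

Fix a partition satisfying (H1) and (H2). It also has the following property.

- **(H3)** If $W$ is a block of layering $g$, and $U\subseteq W$ has $|U|\le|W|/2$, then $\partial_{H_g}(U)=\Omega(k_g|U|)$.

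To see this, give each path of length $\ell$ the weight $k_g^{1-\ell}$. Recall that $k_g=\Theta(n/(t\lambda))$. By (H2), the $(g,g)$-paths in $\mathcal P(u,v)$ have total weight $\Omega(1/\lambda)$ for any distinct $u,v\in W$. Summing over $u\in U$ and $v\in W\setminus U$ gives weight $\Omega(k_g|U|)$. Each of these paths uses an edge of $H_g$ leaving $U$. By (H1), an edge lies on $O(k_g^{\ell-1})$ paths of length $\ell$ in $H_g$, so it carries total weight $O(1)$. This proves (H3).

### Step 4: making the degrees exact

Define the signed errors
$$D_g(v)=\begin{cases}\deg_{H_g}(v)-k_g&\text{if }v\in V^+,\\ k_g-\deg_{H_g}(v)&\text{if }v\in V^-.\end{cases}$$
Since $B$ is regular and each block has two sides of equal size,
$$\sum_{g}D_g(v)=0\ \text{ for every }v,\qquad\sum_{v\in W}D_g(v)=0\ \text{ for every block $W$ of layering }g.\tag{3}$$

Let $g\ne h$, and let $u,v$ be distinct vertices in the same $(g,h)$-cell. A *transfer* adds $\mathbf 1_v-\mathbf 1_u$ to $D_g$ and subtracts it from $D_h$. Transfers preserve (3).

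A transfer is carried out by taking a $(g,h)$-path from $u$ to $v$ and moving each of its edges from $H_g$ to $H_h$ or vice versa. Indeed, a step of the path from $a$ to $b$ contributes $\mathbf 1_b-\mathbf 1_a$ to $D_g$, and these contributions telescope. Since the path lies in a cell, every moved edge lies inside a block of its new layering.

We first plan transfers that remove all errors, and then find edge-disjoint paths for them.

**Planning the transfers.** Suppose that an integer function $f$ has sum zero on every $(g,h)$-cell. By pairing its positive and negative units within cells, we can subtract $f$ from $D_g$ and add it to $D_h$, using each vertex $v$ in $|f(v)|$ transfers. Fix one block $Q_j$ of each layering $j$. We use two operations of this kind.

- *Gather $D_g$ into $Q_j$ using $h$*, where $g,h,j$ are distinct. For each $(g,h)$-cell, spread the sum of $D_g$ on that cell in integers, as evenly as possible, over the cell's vertices in $Q_j$. Only $D_g$ and $D_h$ change, and $D_g$ becomes supported on $Q_j$. By (L2), each cell has at least $n/t^3$ vertices in $Q_j$. So $\|D_g\|_\infty$ grows by a factor of at most $2t^3$.
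- *Clear $D_g$ using $j$*, where $g\ne j$ and $D_g$ is supported on $Q_j$. By (3), $D_g$ has sum zero on every $(g,j)$-cell. So we may add $D_g$ to $D_j$ and replace $D_g$ by zero.

Apply them as follows.

1. Gather $D_1$ into $Q_3$ using $2$, and then clear $D_1$ using $3$. Now $D_1=0$.
2. For $g=3,\dots,m$, gather $D_g$ into $Q_1$ using $2$. By (3), $D_2$ is now also supported on $Q_1$.
3. For $g=2,\dots,m$, clear $D_g$ using $1$. Now $D_2=\dots=D_m=0$, so $D_1=0$ by (3).

By (H1), all errors after stage 1 are $O(t^3n^{2/3})$. After stage 2, we have $\sum_g\|D_g\|_\infty=O(mt^6n^{2/3})$. Altogether, each vertex is used in $O(mt^6n^{2/3})\le n^{0.7}$ transfers.

**Finding the paths.** For each planned transfer in turn, choose a $(g,h)$-path in $\mathcal P(u,v)$, always with respect to the partition fixed in Step 3. Call a vertex *full* if it meets at least $n^{0.9}$ edges of the paths chosen so far. We require the new path to have no previously chosen edge and no full interior vertex.

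At all times, there are $O(n^{1.7})$ chosen edges, and hence $O(n^{0.8})$ full vertices. The chosen edges form a graph of maximum degree at most $n^{0.9}+2+n^{0.7}\le2n^{0.9}$. Since $\ell\ge2$, every edge of a candidate path meets an interior vertex. So our requirements exclude only $O(n^{0.9}n^{\ell-2})$ paths. By (H2), a suitable path remains.

Now carry out all the transfers, and let $R_g$ be the graph obtained from $H_g$. The paths are edge-disjoint, so their effects add up and $R_g$ is $k_g$-regular. Its edges lie inside the blocks of layering $g$. At most $2n^{0.9}=o(k_g)$ edges have moved at each vertex, so (H3) still holds for $R_g$, with a smaller constant. This proves Proposition 5, and hence Theorem 2. ∎

## 4. Proof of Theorem 1

Decreasing $\nu$ weakens the hypothesis, so assume that $\nu\le\min\{\alpha,1-\alpha\}$. Put $\beta=\nu^2/2$. In any $k$-regular bipartite graph, a set $U$ spans at most $|U|^2/4$ edges. Hence
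$$\partial(U)\ge k|U|/4\qquad\text{whenever }|U|\le3k/2.\tag{4}$$

**Part (b).** By Theorem 2, it suffices to show that $B(G)$ is a $\beta$-expander. Let $U=S^+\cup T^-$ with $|U|\le n$. By (4), we may assume that $|U|>3r/2$. Regularity gives $\partial(U)\ge r\big||S|-|T|\big|$, so we may also assume that $\big||S|-|T|\big|<\nu n/2$.

Then $|S|=|U|/2\pm\nu n/4$, which lies between $\tau n$ and $(1-\tau)n$. By robust outexpansion, at least $\nu n/2$ vertices outside $T$ have at least $\nu n$ inneighbours in $S$. Thus $\partial(U)\ge\nu^2n^2/2\ge\beta r|U|$, as required.

**Part (a).** Replace each edge of $G$ by two opposite arcs. The resulting digraph $G_1$ is an $r$-regular robust $(\nu,\tau)$-outexpander. By the argument above, $B(G_1)$ is a $\beta$-expander.

Take a maximal family of edge-disjoint copies of $K_{4,4}$ in $G$. Split each copy, with classes $X,Y$ say, into two $8$-cycles. Orient all edges of one cycle from $X$ to $Y$, and all edges of the other from $Y$ to $X$. The remaining $O(n^{7/4})$ edges form a graph with even degrees; orient them along Euler tours. This gives an $(r/2)$-regular orientation $G_2$ of $G$.

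Each chosen $K_{4,4}$ gives two copies of $K_{4,4}$ in $B(G_1)$, and $B(G_2)$ contains a spanning cycle of each. A cut that splits such a copy contains at most $16$ of its edges and at least two edges of the cycle. So, for $3r/4<|U|\le n$ and large $n$,
$$\partial_{B(G_2)}(U)\ge\tfrac18\big(\partial_{B(G_1)}(U)-O(n^{7/4})\big)\ge\tfrac{\beta}{5}\cdot\tfrac r2\,|U|.$$
Smaller sets are covered by (4). Hence $B(G_2)$ is a $(\beta/5)$-expander. By Theorem 2, $G_2$ has a Hamilton decomposition, and therefore so does $G$.

**The algorithm.** Apart from Steps 2 and 3 of Section 3, the proof uses only searches through subgraphs of bounded size, breadth-first search, Euler tours, bipartite matchings and linear algebra over $\mathbb F_2$. For fixed $\alpha,\nu$, these take polynomial time. We make the two random steps deterministic by the method of conditional expectations.

For each of the $n^{2+o(1)}$ estimates in (L2)–(L4), let $\xi$ be the difference between the quantity and its main term, divided by $\Delta$. In (L4), put $\xi=0$ if $u,v$ lie in different cells. We always have $|\xi|=O(n)$, and we showed that $|\xi|\le n^{3/5}$ except with probability $n^{-\omega(1)}$. Thus
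$$\Psi=\#\{e:\text{(L1) fails for }e\}+n^{-40}\sum_\xi\xi^{60}$$
has expectation $o(1)$. Any outcome with $\Psi<1$ satisfies (L1)–(L4). We find one by fixing the entries of the orderings one at a time, never increasing the conditional expectation of $\Psi$.

To compute that expectation, expand the powers. This gives polynomially many terms, of two kinds.

- A term from (L2) or (L4) depends on the positions of $O(1)$ vertices in at most three orderings. We enumerate these positions.
- A term from (L1) or (L3) depends only on $|\Gamma(e)|$ and on whether $g\in\Gamma(e)$, for one $g$ and at most $60$ edges $e$. The orderings remain independent under the conditioning. So we can compute the joint distribution of these data one ordering at a time, keeping at most $(2m+2)^{60}$ states and enumerating the positions of the ends of the edges.

All the probabilities involved are rationals of polynomial bit length.

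For Step 3, use the same sum of $60$th powers. Now $\xi$ is the deviation of a degree from its mean, or the deviation of a path count from its mean divided by $n^{\ell-2}$. Each term of the expansion depends on $O(1)$ independent edge choices, so its conditional expectation is again computable by enumeration. An outcome with all $|\xi|<n^{2/3}$ satisfies (H1) and (H2). This completes the proof of Theorem 1. ∎
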